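\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage,microtype,url}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Exact thresholds for $3$- and $4$-colorability of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
With high probability, a random $d$-regular graph is $3$-colorable if $d \le 4$ and is not if $d \ge 6$. We settle the remaining case, proving the prediction from statistical physics that random $5$-regular graphs are $3$-colorable. We also prove that random $d$-regular graphs are $4$-colorable exactly when $d \le 9$, and we determine their chromatic number for all $d \le 13$. The main step shows that a second moment argument needs to examine only those pairs of colorings whose joint statistics are symmetric in the colors, just as if the edges carried random permutations. For every $k \ge 3$, this gives $k$-colorability whenever
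\[
d \le 2k \ln k - \ln k - 2 \, ,
\]
leaving at most two undecided degrees for each $k$. Earlier bounds either left a gap of about $\ln k$ or required $k$ to be sufficiently large.
\end{abstract}

\section{Introduction}

Let $G(n,d)$ be a uniformly random simple $d$-regular graph on $n$ vertices. Throughout, $d \ge 3$ and $k \ge 3$ are fixed, and $n \to \infty$ with $dn$ even. We ask for which $d$ this graph is $k$-colorable with high probability.

The first moment method shows that with high probability there is no $k$-coloring if
\begin{equation}
\label{eq:upper}
d > 2k \ln k - \ln k \, ,
\end{equation}
and this holds for $k=2$ as well; see~\cite{kpw}. In the other direction, Kemkes, P\'erez-Gim\'enez, and Wormald~\cite{kpw}, building on Achlioptas and Naor~\cite{an} and Achlioptas and Moore~\cite{am}, proved $k$-colorability for $d < 2(k-1)\ln(k-1)$. Shi and Wormald~\cite{sw} analyzed algorithms that $3$-color $G(n,4)$ and $4$-color $G(n,6)$. For sufficiently large $k$, Coja-Oghlan, Efthymiou, and Hetterich~\cite{ceh} came within $2\ln 2+o_k(1)$ of~\eqref{eq:upper}.

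The first degree that these results leave open is $d=5$. Cavity calculations~\cite{kpw-physics,zk} predict that $G(n,5)$ is $3$-colorable, and also that $G(n,9)$ is $4$-colorable. D\'iaz, Kaporis, Kemkes, Kirousis, P\'erez, and Wormald~\cite{diaz} derived the first prediction from an unproved hypothesis, supported by numerical evidence, about the maximum of a function of four variables. We prove both predictions unconditionally.

\begin{theorem}
\label{thm:main}
With high probability, $G(n,5)$ is $3$-colorable and $G(n,9)$ is $4$-colorable.
\end{theorem}

\begin{theorem}
\label{thm:all}
For every $k \ge 3$, $G(n,d)$ is $k$-colorable with high probability if
\[
d < d_k^* := \frac{2 \ln (k-1)}{\ln \big( (k-1)^2/(k^2-3k+3) \big)} \, .
\]
Moreover, $d_k^* > 2k\ln k - \ln k - 2$.
\end{theorem}

For $k=3,\ldots,8$ we have $d_k^* \approx 4.82$, $8.74$, $13.35$, $18.46$, $23.96$, $29.79$. Together with~\eqref{eq:upper}, the two theorems give the following chromatic numbers with high probability:
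\begin{center}
\begin{tabular}{c|cccccc}
$d$ & 3--5 & 6--9 & 10--13 & 15--18 & 20--23 & 26--29 \\ \hline
$\chi(G(n,d))$ & 3 & 4 & 5 & 6 & 7 & 8
\end{tabular}
\end{center}
The results cited above do not decide $d=5,7,8,9,12,13,17,18,22,23,28$, or $29$. The first degree that we leave open is $14$. For very large $k$, the bound of~\cite{ceh} remains stronger than Theorem~\ref{thm:all}.

Our starting point is the work of Dani, Moore, and Olson~\cite{dmo} on permuted colorings, where each edge carries a random permutation of the colors. For standard colorings, the second moment is governed by a $k$-by-$k$ matrix of overlaps, and by many more variables if the colorings are weighted. They observed that random permutations reduce this matrix to one number, the fraction of vertices where two colorings agree. This gave them the lower bound $2k\ln k-\ln k-2-\eps$ for the permuted problem on $G(n,m)$ with $k$ large, and they conjectured that the two problems have the same threshold. We do not address that conjecture. We show instead that, on regular graphs, the symmetric calculation already suffices for standard colorings, even weighted ones.

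Why should we be allowed to ignore asymmetric overlaps? Plant a coloring in a random graph, and consider an observer who sees the graph and the colors near $o(n)$ random vertices. Suppose that with constant probability she can find the red vertices to some accuracy. By symmetry, with the same probability she can find the blue ones. Concentration of measure lets us raise both probabilities to $1-o(1)$ by giving her $o(n)$ bits of advice, and a few more revealed vertices can replace the advice. So she knows equally much about every color, and her guess has a symmetric overlap with the planted coloring. If the second moment calculation excludes all nontrivial symmetric overlaps, then she knows essentially nothing. That is enough to make a truncated second moment argument work.

Several ingredients come from earlier work. Revealing random variables in order to remove correlations is the pinning method of~\cite{montanari,ckpz}, and Barbier~\cite{barbier} proved concentration of overlap matrices in Bayesian inference by a different perturbation. Our use of advice is modeled on the blowing-up lemma of information theory~\cite{agk}. Truncating the second moment according to the overlap is taken from~\cite{charting}. Second moment conditions in terms of the entropies of stars and edges appear in~\cite{bbs}. Achlioptas and Vorobyev~\cite{av} also compare a planted model with the uniform one, by other means, in their recent determination of the $k$-SAT threshold.

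We work in the configuration model. Each vertex has $d$ labeled half-edges, and $M$ is a uniformly random perfect matching of the $dn$ half-edges. The resulting multigraph is simple with probability bounded away from zero, and conditioned on this it is $G(n,d)$~\cite[Chapter 9]{jlr}. We write $D(\cdot\|\cdot)$ for relative entropy and $D(m)$ for the entropy of $m$ relative to the uniform distribution. For numbers, $D(p\|p_0)$ refers to Bernoulli distributions.

Section~\ref{sec:second} states the symmetric second moment criterion and reduces it to two lemmas. Section~\ref{sec:weights} applies it to weighted colorings, giving Theorems~\ref{thm:main} and~\ref{thm:all}. Section~\ref{sec:overlap} proves that overlaps are symmetric, and Section~\ref{sec:calculus} collects the analytic estimates. All the numerical values we use can be checked on a calculator.

\section{The symmetric second moment bound}
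\label{sec:second}

An \emph{arc} is an ordered pair $\omega=(a,b)$ of distinct colors, and its reverse is $\bar\omega=(b,a)$. There are $q=k(k-1)$ arcs. A \emph{star} is a tuple $(a;b_1,\ldots,b_d)$ of colors, with \emph{center} $a$ and \emph{leaves} $b_i \ne a$. Its $i$th arc is $(a,b_i)$. Let $\Sigma$ be the set of stars. A vector $x \in \Sigma^n$ puts an arc on each half-edge, and we say that $x$ \emph{fits} $M$ if matched half-edges carry reverse arcs. In that case the centers form a proper coloring. The \emph{type} of $x$ is its empirical distribution on $\Sigma$, and the type of a pair $(x,x')$ is its empirical distribution on $\Sigma^2$.

Fix a distribution $\mu$ on $\Sigma$. We assume that it is invariant under the group $S_k \times S_d$ that permutes the colors and the positions, and that it is positive on every star whose leaves are not all equal. Each arc of a random star is then uniform. Let $K(\omega,\omega')$ be the probability that the second arc is $\omega'$ given that the first is $\omega$. Let $R$ be the permutation matrix of reversal, and let $T=KR$. These matrices are doubly stochastic. We call $\mu$ \emph{stable} if the eigenvalues $\xi_1,\ldots,\xi_{q-1}$ of $T$ on $\one^\perp$ are real and satisfy
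\[
-\frac{1}{\sqrt{d-1}} < \xi_i < \frac{1}{d-1} \, .
\]

For a distribution $\nu$ on $\Sigma^2$, let $\nu_e$ be the distribution of the pair of $i$th arcs, where $i$ is uniformly random, and define
\[
F(\nu) = D(\nu \,\|\, \mu \otimes \mu) - \frac{d}{2} D(\nu_e) \, .
\]
We call $\nu$ a \emph{symmetric coupling} if
\begin{itemize}
\item both its marginals are $\mu$, and as a matrix it is symmetric and positive semidefinite;
\item it is invariant under $S_k \times S_d$, acting on both stars at once; and
\item $\nu_e$ is invariant under reversing both arcs.
\end{itemize}

\begin{theorem}
\label{thm:criterion}
Suppose that $\mu$ is stable, and that $F(\nu)>0$ for every symmetric coupling $\nu \ne \mu\otimes\mu$. Then $G(n,d)$ is $k$-colorable with high probability.
\end{theorem}

\begin{proof}
Give each $x \in \Sigma^n$ the weight
\[
W(x) = W(x,M) = q^{dn/2} \,\one[x \text{ fits } M] \prod_v \mu(x_v) \, .
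\]
Suppose $x$ puts the arc $\omega$ on $N_\omega$ half-edges. A matching that it fits consists of one bijection for each pair $\{\omega,\bar\omega\}$, so
\begin{equation}
\label{eq:fit}
\Pr[x \text{ fits } M] = \one[N=RN] \,\frac{\prod_{\{\omega,\bar\omega\}} N_\omega!}{(dn-1)!!} \, .
\end{equation}
The same formula holds for a pair $(x,x')$, with pairs of arcs in place of arcs. Hence Stirling's formula gives, uniformly in $\nu$,
\begin{equation}
\label{eq:exponent}
\sum_{(x,x') \text{ of type } \nu} \Exp[W(x)W(x')] \le n^{O(1)} \,\e^{-nF(\nu)} \, .
\end{equation}
Near the product distribution we need the exact constants. We measure distances between types in the $1$-norm, and prove the following lemma in Section~\ref{sec:calculus}.

\begin{lemma}
\label{lem:laplace}
Let $\mu$ be stable, and let $\eps_n \to 0$ with $\eps_n \sqrt{n} \to \infty$. The sum of $\Exp[W(x)]$ over all $x$ with type within $\eps_n$ of $\mu$ tends to
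\[
C_1 = \prod_i \big(1-(d-1)\xi_i\big)^{-1/2} \, .
\]
The sum of $\Exp[W(x)W(x')]$ over all pairs with type within $\eps_n$ of $\mu\otimes\mu$ tends to $C_1^2 C_2$, where
\[
C_2 = \prod_{i,j} \big(1-(d-1)\xi_i\xi_j\big)^{-1/2} \, .
\]
\end{lemma}

Call $x$ \emph{typical} if its type is within $n^{-2/5}$ of $\mu$, and let $Z$ be the total weight of the typical $x$. Then $\Exp[Z] \to C_1$. The \emph{planted model} is the distribution on pairs $(x,M)$, with $x$ typical, given by
\[
\Pr\nolimits^*[x,M] = \frac{\Pr[M] \, W(x,M)}{\Exp[Z]} \, .
\]
Given $x$, the matching is uniform among those that $x$ fits. Given $M$, a typical $x$ has probability $W(x)/Z$. The next lemma, proved in Section~\ref{sec:overlap}, is where symmetry enters.

\begin{lemma}
\label{lem:overlap}
Assume the hypotheses of Theorem~\ref{thm:criterion}. Draw $M$ from the planted model, and draw $x$ and $x'$ independently given $M$. Then the type of $(x,x')$ tends to $\mu\otimes\mu$ in probability.
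\end{lemma}

Choose $\eps_n \ge n^{-2/5}$ tending to zero so slowly that this type is within $\eps_n$ of $\mu\otimes\mu$ with probability at least $1-\eps_n^2$. Call $M$ \emph{good} if $Z>0$ and the conditional probability of this event given $M$ is at least $1-\eps_n$. By Markov's inequality, a planted $M$ is good with probability at least $1-\eps_n$. So the truncated count $Y = Z \cdot \one[M \text{ good}]$ satisfies $\Exp[Y] \to C_1$. For every $M$, the pairs with type within $\eps_n$ of $\mu\otimes\mu$ have total weight at least $(1-\eps_n)Y^2$. Therefore
\begin{equation}
\label{eq:ratio}
\limsup_{n\to\infty} \frac{\Exp[Y^2]}{\Exp[Y]^2} \le C_2 = \exp \Big( \sum_{\ell \ge 1} \alpha_\ell \delta_\ell^2 \Big) < \infty \, ,
\end{equation}
where we expanded $\ln C_2$ in a power series and set
\[
\alpha_\ell = \frac{(d-1)^\ell}{2\ell} \, , \qquad \delta_\ell = \sum_i \xi_i^\ell = \tr T^\ell - 1 \, .
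\]

Let $X_\ell$ be the number of cycles of length $\ell$. For uniform $M$, these converge jointly to independent Poisson variables with means $\alpha_\ell$. The same count of factorial moments applies in the planted model, conditioned on $x$. There are $(1+o(1))\,nd(d-1)K(\omega,\omega')/q$ ways to choose a vertex and an ordered pair of its half-edges carrying $\omega$ and $\omega'$. Any $j$ disjoint pairs of half-edges with reverse arcs are all matched with probability $(1+o(1))(q/dn)^j$, for fixed $j$. So the mean of $X_\ell$ tends to $\alpha_\ell \tr T^\ell$, and collections of disjoint cycles contribute the product of these means. Overlapping collections have more edges than vertices, and contribute $O(1/n)$. Thus in the planted model the $X_\ell$ converge to independent Poisson variables with means $\alpha_\ell(1+\delta_\ell)$. This remains true if we bias $M$ by $Y$ rather than by $Z$, since the two distributions differ by $o(1)$ in total variation.

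These two Poisson limits and~\eqref{eq:ratio} are the hypotheses of the small subgraph conditioning theorem~\cite[Theorem 9.12]{jlr}. It states that $Y/\Exp[Y]$ converges in distribution, jointly with the $X_\ell$, to $\prod_\ell (1+\delta_\ell)^{X_\ell} \e^{-\alpha_\ell\delta_\ell}$. It also states that this limit is almost surely positive unless $X_\ell>0$ for some $\ell$ with $\delta_\ell=-1$. Here $K$ is positive on any two arcs with the same first color, and the complete graph on $k$ colors has closed walks of every length $\ell \ge 2$. So $\delta_\ell>-1$ for $\ell \ge 2$. It follows that $\Pr[Y=0 \text{ and } X_1=0] \to 0$, and conditioning on a simple graph finishes the proof.
\end{proof}

\section{Weighted colorings}
\label{sec:weights}

We now choose $\mu$. Write $r=k-1$, and let
\[
\mu(a;b_1,\ldots,b_d) = \frac{w(b_1,\ldots,b_d)}{k r^d} \, , \qquad
w(b_1,\ldots,b_d) = 1 - \lambda \sum_{i<j} \big( r \,\one[b_i=b_j] - 1 \big) \, .
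\]
For Theorem~\ref{thm:all} we take $\lambda=0$. For Theorem~\ref{thm:main} we take $\lambda=1/30$ when $(k,d)=(3,5)$, and $\lambda=1/72$ when $(k,d)=(4,9)$. In each case $w$ has mean $1$, is nonnegative, and can vanish only when all the leaves are equal.

Why is a weight needed? With $\lambda=0$, pairs of colorings that agree at most vertices contribute too much to the second moment in both of these cases. A vertex where such colorings differ tends to have a lopsided neighborhood. Penalizing lopsided neighborhoods increases $F$ at these pairs to first order in $\lambda$, and decreases it only to second order. This is in the spirit of the weights of Achlioptas and Peres~\cite{ap}, and is a soft version of the requirement in~\cite{diaz} that every vertex see both other colors.

First we check stability. We have $K\big((a,b),(a,b')\big) = (1+\lambda)/r - \lambda \one[b=b']$. If $f$ is a function on the colors with mean zero, then $T$ maps $f(b)$ to $f(a)$, and maps $f(a)$ to $-\frac{1+\lambda}{r} f(a) - \lambda f(b)$. On the orthogonal complement of these functions and the constants, $T=-\lambda R$. So each $\xi_i$ is either $\pm\lambda$ or a root of
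\[
\xi^2 + \frac{1+\lambda}{r} \,\xi + \lambda = 0 \, .
\]
The roots are about $-0.441$ and $-0.076$ for $(3,5)$, and about $-0.290$ and $-0.048$ for $(4,9)$, so both choices are stable. When $\lambda=0$, stability means $d-1<r^2$.

Now let $\nu$ be a symmetric coupling, and let $u$ be the probability that the two centers differ. Looking at one position, let $p$ be the probability that the leaves differ given that the centers agree, and let $c$ be the probability that the leaves agree given that the centers differ. For $\mu\otimes\mu$ these are
\[
u_0 = \frac{r}{k} \, , \qquad p_0 = \frac{r-1}{r} \, , \qquad c_0 = \frac{r-1}{r^2} \, .
\]
Invariance under reversal gives $(1-u)p=uc$. The distribution of the two centers is a positive semidefinite $k$-by-$k$ matrix whose entries sum to $1$. Its trace is therefore at least $1/k$, so $u \le u_0$.

Condition on the two centers. Let $m$ be the distribution of the pair of leaves at one position, which lives on $r^2$ points. Let $G$ be the relative entropy of all $d$ pairs of leaves, with respect to their conditional distribution under $\mu\otimes\mu$, minus $(d/2)D(m)$. By symmetry, $G$ takes one value $G_=$ when the centers agree and one value $G_{\ne}$ when they differ. The chain rule gives
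\begin{equation}
\label{eq:chain}
F(\nu) = (1-u) \,G_= + u \,G_{\ne} - \kappa D(u\|u_0) \, , \qquad \text{where } \kappa = \frac{d}{2}-1 \, .
\end{equation}
Let $D_+(c\|c_0)$ equal $D(c\|c_0)$ if $c \ge c_0$, and $0$ otherwise.

\begin{lemma}
\label{lem:local}
For each of our choices of $\lambda$, we have $G \ge D(m)$ and
\[
G_= \ge \kappa_1 D(p\|p_0) \, , \qquad G_{\ne} \ge \kappa_2 D_+(c\|c_0) - \eta \, ,
\]
where the triple $(\kappa_1,\kappa_2,\eta)$ can be taken to be
\[
\begin{array}{ll}
(d/2,\ d/2,\ 0) & \text{if } \lambda=0, \\
(2.477,\ 2.825,\ 0) & \text{if } (k,d,\lambda)=(3,5,1/30), \\
\text{either } (4.484,\ 4.69,\ 0) \text{ or } (4.484,\ 4.813,\ 0.024) & \text{if } (k,d,\lambda)=(4,9,1/72).
\end{array}
\]
\end{lemma}

This leaves a function of one variable. For each triple, define
\begin{equation}
\label{eq:Phi}
\Phi(u) = \min_{(1-u)p=uc} \Big[ \kappa_1 (1-u) D(p\|p_0) + \kappa_2 \,u D(c\|c_0) \Big] - \eta u - \kappa D(u\|u_0) \, .
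\end{equation}

\begin{lemma}
\label{lem:Phi}
For $u \le u_0$, replacing $D(c\|c_0)$ by $D_+(c\|c_0)$ does not change $\Phi(u)$. If $\lambda=0$ and $d<d_k^*$, then $\Phi>0$ on $[0,u_0)$ and $d-1<r^2$. In each of the two weighted cases, every $u \in [0,u_0)$ has $\Phi(u)>0$ for at least one of the listed triples.
\end{lemma}

\noindent
Both lemmas are proved in Section~\ref{sec:calculus}, as is the estimate for $d_k^*$ in Theorem~\ref{thm:all}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:all}]
In each case $\mu$ is stable. Let $\nu$ be a symmetric coupling with $F(\nu) \le 0$. By~\eqref{eq:chain} and the two lemmas, $u<u_0$ is impossible, so $u=u_0$. Then~\eqref{eq:chain} and $G \ge D(m)$ show that $m$ is uniform for every pair of centers. Hence $\nu_e$ is uniform and $F(\nu)=D(\nu\|\mu\otimes\mu)$, which forces $\nu=\mu\otimes\mu$. Theorem~\ref{thm:criterion} applies.
\end{proof}

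\section{Symmetry of the overlap}
\label{sec:overlap}

This section proves Lemma~\ref{lem:overlap}. Apart from $\Exp[Z]$ and $\Exp[W(x)W(x')]$, all probabilities and expectations refer to the planted model. That model is invariant under relabeling the vertices. It is also invariant under $S_k\times S_d$, where $S_d$ permutes the half-edges at all vertices simultaneously.

Let $v_1,v_2,\ldots$ be independent uniformly random vertices, and let $\F_t$ be the data
\[
\F_t = (M,\ v_1, x_{v_1},\ \ldots,\ v_t, x_{v_t}) \, .
\]
Let $\pi_v^t$ be the conditional distribution of $x_v$ given $\F_t$. For $S \subseteq \Sigma$, define the error of the best estimate of which stars lie in $S$, and its mean:
\[
L_t(S) = \frac{1}{n} \sum_v \big( \one[x_v \in S] - \pi_v^t(S) \big)^2 \, , \qquad e_t(S) = \Exp[L_t(S)] \, .
\]
Then $e_t(S)$ lies in $[0,1]$ and is nonincreasing in $t$. Our first lemma says that revealed stars can replace advice.

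\begin{lemma}
\label{lem:advice}
Let $A$ be a function of $(x,M)$ taking at most $\e^h$ values, and let $f_1,\ldots,f_n$ be functions of $(M,A)$. Then for any $t' \ge 1$,
\[
e_{t'}(S) \le \Exp \Big[ \frac{1}{n} \sum_v \big( \one[x_v \in S] - f_v \big)^2 \Big] + \frac{h}{2t'} \, .
\]
\end{lemma}

\begin{proof}
The chain rule for mutual information gives
\[
h \ge I(A;\F_{t'} \mid M) = \sum_{t<t'} \frac{1}{n} \sum_v I(A;x_v \mid \F_t) \, ,
\]
so some $t<t'$ contributes at most $h/t'$. For this $t$, Pinsker's inequality shows that the mean square of $\Pr[x_v \in S \mid \F_t,A] - \pi_v^t(S)$, averaged over $v$, is at most $h/(2t')$. By orthogonality, this is exactly the amount by which knowing $A$ lowers the error $e_t(S)$. The estimate $\Pr[x_v \in S \mid \F_t,A]$ is at least as good as $f_v$, and $e_{t'}(S) \le e_t(S)$.
\end{proof}

\begin{lemma}
\label{lem:blowup}
Fix $\delta>0$. Let $\mathcal{A}$ be a subset of the support of the planted model that has probability at least $\delta$ and is closed under relabeling the vertices. Then with probability $1-o(1)$, there is a pair $(\tilde x,\tilde M) \in \mathcal{A}$ that differs from $(x,M)$ in $O(n^{3/5})$ stars and edges.
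\end{lemma}

\begin{proof}
Some typical $\tilde x$ has $\Pr[\mathcal{A} \mid \tilde x] \ge \delta$, and so does every relabeling of it. Condition on $x$. Since both vectors are typical, we can relabel $\tilde x$ to agree with $x$ outside at most $n^{3/5}$ vertices.

Let $M'$ be uniform among the matchings that $\tilde x$ fits. Both $M$ and $M'$ consist of independent uniform bijections, one for each pair $\{\omega,\bar\omega\}$. Suppose we delete a specified element from each side of a uniform bijection, joining their partners if they were not matched to each other. The result is again uniform, and at most two edges have been removed. After $O(n^{3/5})$ such deletions, $M$ and $M'$ become uniform bijections between the same sets. So we can couple them to differ in $O(n^{3/5})$ edges.

Finally, consider the least number of edges of $M'$ that must be changed to reach some $\tilde M$ with $(\tilde x,\tilde M) \in \mathcal{A}$. A transposition in one bijection changes this number by at most $2$. By Azuma's inequality for random permutations~\cite{mcdiarmid}, it deviates from its mean by $s$ with probability at most $2\e^{-\Omega(s^2/n)}$. It is zero with probability at least $\delta$, so its mean is $O(\sqrt{n})$, and it is at most $n^{3/5}$ with probability $1-o(1)$.
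\end{proof}

We now choose how many stars to reveal. Consider the times $\lceil n^{2/3} \rceil \lceil \ln n \rceil^{2j}$ for $0 \le j \le \ln\ln n$. Since $\sum_S e_t(S)$ is bounded and each term is monotone, two consecutive times $t<t'$ in this list satisfy
\begin{equation}
\label{eq:flat}
e_t(S) - e_{t'}(S) = o(1) \quad \text{for all } S \, .
\end{equation}
Fix them for the rest of the section. Note that $n^{2/3} \le t = o(n)$ and $t \ln n = o(t')$.

\begin{lemma}
\label{lem:conc}
For every $S$, we have $L_t(S)-e_t(S) \to 0$ in probability.
\end{lemma}

\begin{proof}
This difference is bounded and has mean zero. If the lemma fails, there is therefore a $\delta>0$ such that $\Pr[L_t(S) \le e_t(S)-\delta] \ge \delta$ for infinitely many $n$. Let $\mathcal{A}$ consist of the pairs in the support for which \emph{some} choice of $v_1,\ldots,v_t$ gives $L_t(S) \le e_t(S)-\delta$. Lemma~\ref{lem:blowup} applies to $\mathcal{A}$.

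Given $(x,M)$, use a fixed rule to pick a nearby pair $(\tilde x,\tilde M) \in \mathcal{A}$, along with vertices $\tilde v_1,\ldots,\tilde v_t$ that witness its membership. Let the advice $A$ list the edges of $\tilde M \setminus M$, these vertices, and their stars in $\tilde x$. From $M$ and $A$ we can compute the conditional probabilities $\pi_v^t(S)$ that belong to this altered data; call them $f_v$. If there is no nearby pair, let $A$ say so and set $f_v=0$.

The advice takes $\e^{O(t \ln n)}$ values. Since $x$ and $\tilde x$ differ in $o(n)$ stars, the estimates $f_v$ have mean error at most $e_t(S)-\delta+o(1)$ for $x$. Lemma~\ref{lem:advice} gives $e_{t'}(S) \le e_t(S)-\delta+o(1)$, contradicting~\eqref{eq:flat}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
First we express the overlap in terms of the conditional marginals. For any time $\tau$, orthogonality and the Cauchy-Schwarz inequality give
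\begin{align*}
e_\tau(S) - e_{\tau+1}(S)
&= \frac{1}{n^2} \sum_{v,v'} \Exp \Big[ \Var\big( \Pr[x_v \in S \mid \F_\tau, x_{v'}] \,\big|\, \F_\tau \big) \Big] \\
&\ge \frac{1}{n^2} \sum_{v,v'} \Exp \Big[ \Cov\big( \one[x_v \in S], \one[x_{v'} \in S] \,\big|\, \F_\tau \big)^2 \Big] \, .
\end{align*}
Suppose the left side tends to zero for every $S$. Let $a_1,\ldots,a_n \in [0,1]$ be coefficients that are conditionally independent of $x$ given $\F_\tau$. Expanding the square shows that
\begin{equation}
\label{eq:decor}
\frac{1}{n} \sum_v a_v \big( \one[x_v \in S] - \pi_v^\tau(S) \big) \to 0
\end{equation}
in mean square. Let $x'$ be a conditionally independent copy of $x$ given $\F_\tau$. Applying~\eqref{eq:decor} to $x$ and then to $x'$, we find that in probability
\begin{equation}
\label{eq:Q}
\text{type of } (x,x') = Q_\tau + o(1) \, , \qquad \text{where } Q_\tau = \frac{1}{n} \sum_v \pi_v^\tau \otimes \pi_v^\tau \, .
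\end{equation}

By~\eqref{eq:flat}, this applies with $\tau=t$. Using~\eqref{eq:decor} with $a_v=\pi_v^t(S)$, we also have
\[
L_t(S) = \mu(S) - Q_t(S \times S) + o(1)
\]
in probability. A symmetric matrix is determined linearly by its sums over the sets $S\times S$. Hence Lemma~\ref{lem:conc} implies that $Q_t - \Exp[Q_t] \to 0$ in probability.

Pass to any subsequence on which $\Exp[Q_t]$ converges, say to $\nu$. Then the type of $(x,x')$ tends to $\nu$ in probability. The matrix $\Exp[Q_t]$ is symmetric, positive semidefinite, and invariant under $S_k\times S_d$. Both $x$ and $x'$ are typical and fit $M$, so $\nu$ has marginals $\mu$ and $\nu_e$ is invariant under reversal. Thus $\nu$ is a symmetric coupling.

Next we show that $F(\nu) \le 0$. Suppose instead that $F(\nu)=3\eps>0$. Let $\mathcal{B}$ be the set of pairs whose type has $F \ge 2\eps$. Since $F$ is continuous on distributions supported within the support of $\mu\otimes\mu$, we have $(x,x') \in \mathcal{B}$ with probability $1-o(1)$. Fix $v_1,\ldots,v_t$, and let $Z_t$ be the total weight of the typical vectors that agree with $x$ at these vertices. A given matching and list of revealed stars have probability $\Pr[M] Z_t/\Exp[Z]$, where $\Pr[M]$ is uniform. So $Z_t \le \e^{-\eps n}$ with probability at most $|\Sigma|^t \e^{-\eps n}/\Exp[Z]$. Given $\F_t$, each $x'$ has probability at most $W(x')/Z_t$. Therefore
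\[
\Pr[(x,x') \in \mathcal{B}] \le \frac{|\Sigma|^t \,\e^{-\eps n}}{\Exp[Z]} + \frac{\e^{\eps n}}{\Exp[Z]} \sum_{(x,x') \in \mathcal{B}} \Exp[W(x)W(x')] \, .
\]
The first term tends to zero because $t=o(n)$. The second tends to zero by~\eqref{eq:exponent}, since there are polynomially many types. This is a contradiction.

The hypothesis of Theorem~\ref{thm:criterion} now gives $\nu=\mu\otimes\mu$. As the subsequence was arbitrary, $e_t(S) \to \mu(S)-\mu(S)^2$ for every $S$.

It remains to remove the revealed stars. The constant estimate $\mu(S)$ has mean error $\mu(S)-\mu(S)^2+o(1)$. By orthogonality, this error equals
\[
e_0(S) + \frac{1}{n} \sum_v \Exp\big[ (\pi_v^0(S)-\mu(S))^2 \big] \, .
\]
Since $e_0(S) \ge e_1(S) \ge e_t(S)$, we conclude both that $Q_0 \to \mu\otimes\mu$ and that $e_0(S)-e_1(S) \to 0$. So~\eqref{eq:Q} holds with $\tau=0$, which proves the lemma.
\end{proof}

\section{The remaining calculus}
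\label{sec:calculus}

\begin{proof}[Proof of Lemma~\ref{lem:laplace}]
A pair of stars can be viewed as one star whose arcs are those of the tensor square of the complete graph on $k$ colors, with $T \otimes T$ in place of $T$. The following facts hold for both single stars and pairs.
\begin{itemize}
\item The graph of arcs is connected and not bipartite.
\item Any two arcs with the same tail are the first arcs of two stars in the support that agree in all other positions.
\item The eigenvalues of $T$ on $\one^\perp$ are real and less than $1/(d-1)$. For pairs, they are the $\xi_i$, each taken twice, and the products $\xi_i\xi_j$.
\end{itemize}
Using only these facts, we show that the first sum tends to $\det(I-(d-1)T)^{-1/2}$, where from now on all matrices act on $\one^\perp$. This proves both claims.

Draw the $x_v$ independently from $\mu$, and let $g=(N-\Exp[N])/\sqrt{dn/q}$. The covariance matrix of $g$ is $C=I+(d-1)K$. It is nonsingular, because the differences between the arc counts of stars in the support span $\one^\perp$. Let $H \subset \one^\perp$ be the subspace fixed by $R$, which has dimension $q/2-1$. By~\eqref{eq:fit} and Stirling's formula, our sum is the expectation, restricted to types within $\eps_n$ of $\mu$, of
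\begin{equation}
\label{eq:summand}
(1+o(1)) \,\one[g \in H] \; 2^{-1/2} \,(2\pi dn/q)^{q/4} \,\e^{(1/4+o(1))|g|^2} \, .
\end{equation}

For $0 \le s \le d-1$, the matrix $C(s)=I+sK$ is positive definite, and
\[
I-sT = C(s) \big( C(s)^{-1}(I+R) - R \big) \, .
\]
The second factor is the identity on the orthogonal complement of $H$. Hence
\begin{equation}
\label{eq:det}
\det(I-sT) = \det C(s) \cdot \det \big( 2C(s)^{-1}-I \big)\big|_H \, ,
\end{equation}
where the last matrix is restricted as a quadratic form. The left side never vanishes, and the form is the identity at $s=0$. By continuity, $2C^{-1}-I$ is positive definite on $H$.

Uniformly in our range, the type $\mu+\gamma/\sqrt{n}$ has probability proportional to
\[
(1+o(1)) \exp\Big( -\big(\tfrac12+o(1)\big) \sum_\sigma \gamma(\sigma)^2/\mu(\sigma) \Big) \, ,
\]
with the usual Gaussian normalization. Here $g$ is a linear function of $\gamma$, and $\sum_\sigma \gamma(\sigma)^2/\mu(\sigma) \ge g^\top C^{-1} g$. So the product of this probability and~\eqref{eq:summand} is dominated by a Gaussian in $\gamma$, and we may replace the sum over types by an integral.

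To do so we need the spacing of the imbalance vector $(N_\omega-N_{\bar\omega}) \in \mathbb{Z}^{q/2}$. Let $\iota_\omega=-\iota_{\bar\omega}$ be the contribution of one arc, and let $\Lambda$ be the lattice generated by the differences between imbalances of stars in the support. All its vectors have even sum. Modulo $\Lambda$, the vector $\iota_\omega$ depends only on the tail of $\omega$, and changes sign between adjacent tails. The graph is connected and has an odd cycle, so the quotient has order at most $2$. Thus $\Lambda$ is exactly the lattice of vectors with even sum, and since $dn$ is even the imbalance lies in $\Lambda$. In orthonormal coordinates, the imbalance is $\sqrt{2dn/q}$ times the component of $g$ orthogonal to $H$. The constraint $g \in H$ therefore contributes a cell volume of $2\,(2dn/q)^{-q/4}$. Writing $\varphi_C$ for the Gaussian density with covariance $C$, the limit is
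\[
2^{1/2} \pi^{q/4} \int_H \varphi_C(g) \,\e^{|g|^2/4} \,\mathrm{d}g = \Big( \det C \cdot \det \big(2C^{-1}-I\big)\big|_H \Big)^{-1/2} \, .
\]
Now apply~\eqref{eq:det} with $s=d-1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Fix the centers $a,a'$. Draw $d$ pairs of leaves $(b_i,b_i')$ independently from $m$, and let $P$ be the expectation of $w(b_1,\ldots,b_d)\,w(b_1',\ldots,b_d')$. We apply the inequality $D(\rho\|\rho') \ge \Exp_\rho [f] - \ln \Exp_{\rho'} [\e^f]$ to the function $f=\sum_i \ln\big(r^2 m(b_i,b_i')\big)$. This gives
\begin{equation}
\label{eq:DV}
G \ge \frac{d}{2} D(m) - \ln P \, .
\end{equation}
If $\lambda=0$ then $P=1$, and the lemma follows from the data processing inequality.

For the weighted cases we compute $P$. Write $r\one[b=\tilde b]-1=\langle \phi(b),\phi(\tilde b)\rangle$, where the coordinates of $\phi$ are an orthonormal basis for the mean-zero functions on the $r$ colors other than $a$. Define $\phi'$ similarly for $a'$. For $(b,b')$ drawn from $m$, let
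\[
\beta = \Exp[\phi(b)] \, , \qquad \beta' = \Exp[\phi'(b')] \, , \qquad \Theta = \Exp[\phi(b) \phi'(b')^\top] \, .
\]
By symmetry $|\beta|=|\beta'|$. Two pairs of positions share two, one, or no elements, so with $\|\cdot\|$ the Frobenius norm,
\begin{equation}
\label{eq:P}
P = 1 - 2\lambda \binom{d}{2} |\beta|^2 + \lambda^2 \binom{d}{2} \left( \|\Theta\|^2 + 2(d-2) \,\beta^\top \Theta \beta' + \binom{d-2}{2} |\beta|^4 \right) .
\end{equation}

If $a=a'$ then $\beta=0$ and $D(m)=D(p\|p_0)$, and we set $z=0$. If $a \ne a'$, call the values $b=a'$ and $b'=a$ \emph{special}. They have the same probability, which we write as $(1-z)/r$, and the other values of each leaf are equally likely. The function $\psi(b)=\langle\beta,\phi(b)\rangle$ equals $-z$ at the special value and $z/(r-1)$ elsewhere. So $|\beta|^2=z^2/(r-1)$, and by the Cauchy-Schwarz inequality
\[
\beta^\top \Theta \beta' \le \Exp[\psi(b)^2] = \begin{cases} z^2 & k=3 \\ z^2(2-z)/4 & k=4 \, . \end{cases}
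\]

Next we relate $z$ to $c$ when $a \ne a'$. Let $y=(c-c_0)/(1-c_0)$, and let $J$ be the number of special values in the pair $(b,b')$. If $b=b'$ then $J=0$. Conditioned on $b \ne b'$, the mean of $J$ under $m$ therefore exceeds its mean under the uniform distribution by
\[
j = \frac{2(y-z)}{r(1-c)} \, .
\]
Under the conditioned uniform distribution, $J-1$ is a Bernoulli variable if $k=3$. If $k=4$, the generating function of $J$ is $(2+4s+s^2)/7$, which has real roots, so $J$ is a sum of two independent Bernoulli variables. Hoeffding's bound on the moment generating function then shows that the conditional relative entropy is at least $2j^2$ and $j^2$, respectively. By the chain rule,
\begin{equation}
\label{eq:Dm}
D(m) \ge D(c\|c_0) + \tau_k \frac{(y-z)^2}{1-y} \, , \qquad \tau_3=\frac83 \, , \quad \tau_4=\frac47 \, .
\end{equation}
(If $y=1$ then $z=1$, and the last term is absent.) Writing $z_+=\max(z,0)$, we will combine this with the elementary bound
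\begin{equation}
\label{eq:harmonic}
s(y-z)^2 + s' z_+^2 \ge \frac{y^2}{1/s+1/s'} \qquad (y \ge 0,\ s,s'>0) \, .
\end{equation}
Finally, let $\ell(y)=D(c\|c_0)/y^2$. The second derivative of $D(c\|c_0)$ in $c$ is the convex function $1/(c(1-c))$, so Taylor's formula with integral remainder shows that $\ell$ is convex on $[0,1]$. Its values at the ends are $(1-c_0)/(2c_0)$ and $\ln(1/c_0)$. In particular $\ell \le 3/2$ if $k=3$, and $\ell \le 7/4$ if $k=4$.

\medskip\noindent
\emph{The case $(k,d)=(3,5)$.} Here $|z| \le 1$, and $\Theta$ is the mean of a balanced $\pm1$-valued function, so $\Theta^2 \le 2D(m)$ by Pinsker's inequality. Then~\eqref{eq:P} gives
\[
P \le 1 - \frac23 z^2 + \frac{2D(m)+9z^2}{90} \, .
\]
Using $\ln P \le P-1$ in~\eqref{eq:DV}, we get
\[
G \ge \frac{223}{90} D(m) + \frac{17}{30} z^2 \, .
\]
Since $223/90>2.477$, this proves everything except the bound on $G_{\ne}$ for $y \ge 0$. In that case~\eqref{eq:Dm}, \eqref{eq:harmonic}, and $\ell \le 3/2$ give
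\[
G_{\ne} \ge \left( \frac{223}{90} + \frac23 \Big( \frac{135}{892} + \frac{30}{17} \Big)^{-1} \right) D(c\|c_0) \ge 2.825 \,D(c\|c_0) \, .
\]

\medskip\noindent
\emph{The case $(k,d)=(4,9)$.} Let $V=\frac19\sum_{b,b'} (9m(b,b')-1)^2$. Parseval's identity gives $\|\Theta\|^2=V-z^2$, so
\[
P \le 1 + \frac{1}{144} \Big( V - z^2 \big( 66 + \tfrac72 z - \tfrac{21}{4} z^2 \big) \Big) \, .
\]
If $a=a'$ then $V=\frac92(p-p_0)^2 \le \frac94 D(m)$. Hence $G_= \ge (\frac92-\frac1{64}) D(m)$, as required.

Suppose $a \ne a'$. The factor multiplying $z^2$ is at least $64$ for $0 \le z \le 1$, and at least $38$ for $-2 \le z \le 0$. To bound $V$, note that $(s \ln s-s+1)/(s-1)^2$ is decreasing in $s$ and exceeds $4/15$ at $s=9/2$. So the points of mass at most $1/2$ contribute at most $\frac{15}{4}D(m)$ to $V$. Swapping the two colors other than $a,a'$ preserves $m$, so only the point with two special values can have larger mass. If it does, then $z<-1/2$, and its contribution is at most $(|z|+2/3)^2<38z^2$. In all cases,
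\begin{equation}
\label{eq:P49}
P \le 1 + \frac{5}{192} D(m) - \frac49 z_+^2 \, .
\end{equation}
With $\ln P \le P-1$, this gives $G_{\ne} \ge \frac{859}{192} D(m) + \frac49 z_+^2$. That proves $G_{\ne} \ge D(m)$ and settles the case $y \le 0$. For $y \ge 0$ we obtain the first triple:
\[
G_{\ne} \ge \left( \frac{859}{192} + \frac47 \Big( \frac{336}{859} + \frac94 \Big)^{-1} \right) D(c\|c_0) \ge 4.69 \,D(c\|c_0) \, .
\]

For the second triple we use a different tangent, $\ln P \le \frac65 P - 1 - \ln\frac65$. Since $\frac15-\ln\frac65<0.0177$, the bounds~\eqref{eq:P49}, \eqref{eq:Dm}, and~\eqref{eq:harmonic} give
\begin{align*}
G_{\ne} + 0.0177
\ge \frac{143}{32} D(m) + \frac{8}{15} z_+^2
&\ge \frac{143}{32} D(c\|c_0) + \frac{y^2}{2.267-0.392y} \\
&\ge \frac{143}{32} D(c\|c_0) + y^2 (0.437+0.091y) \, .
\end{align*}
We have $\ell(0)=1.75$, $\ell(1/2)<1.395$, and $\ell(1)<1.505$. So the convex function $0.345\,\ell(y)-0.437-0.091y$ is less than $0.17$ at $y=0$, and is negative at $y=1/2$ and $y=1$. It is therefore at most $0.17(1-2y)_+$. As $y^2(1-2y) \le 1/27$, we conclude that
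\[
G_{\ne} \ge \Big( \frac{143}{32}+0.345 \Big) D(c\|c_0) - 0.0177 - \frac{0.17}{27} \ge 4.813 \,D(c\|c_0) - 0.024 \, . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Phi}]
The function $\Phi$ is continuous on $[0,1]$. For $0<u<1$, the bracket in~\eqref{eq:Phi} is strictly convex in the common value of $(1-u)p$ and $uc$. Setting its derivative to zero shows that the minimizers are given, for a parameter $\theta>0$, by
\begin{equation}
\label{eq:param}
\frac{c}{1-c} = \frac{c_0}{1-c_0} \,\theta \, , \qquad
\frac{p}{1-p} = \frac{p_0}{1-p_0} \,\theta^{-\kappa_2/\kappa_1} \, , \qquad
u = \frac{p}{p+c} \, .
\end{equation}
As $\theta$ increases, $u$ decreases from $1$ to $0$, passing through $u_0$ at $\theta=1$. For $u \le u_0$ the minimizer has $c \ge c_0$. It is then also a stationary point of the convex problem with $D_+$ in place of $D$, which proves the first claim.

Along this curve we have
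\[
\Phi(u) = (1-u)A + uB \, , \qquad \Phi'(u) = B-A \, ,
\]
where
\begin{equation}
\label{eq:AB}
A = \kappa_1 \ln \frac{1-p}{1-p_0} - \kappa \ln \frac{1-u}{1-u_0} \, , \qquad
B = \kappa_2 \ln \frac{1-c}{1-c_0} - \kappa \ln \frac{u}{u_0} - \eta \, .
\end{equation}
Thus $A$ and $B$ are the values at $0$ and $1$ of the tangent line to $\Phi$ at $u$. The derivative of $B-A$ with respect to $\ln\theta$ is $-\kappa_2 \Delta$, where
\begin{equation}
\label{eq:Delta}
\Delta = p + c - \kappa \left( \frac{1-p}{\kappa_1} + \frac{1-c}{\kappa_2} \right) .
\end{equation}
So $\Phi''$ has the sign of $\Delta$. Moreover,
\[
\frac{\Delta}{p(1-c)} = \Big(1-\frac{\kappa}{\kappa_2}\Big) + \frac{2c}{1-c} - \Big(\frac{\kappa}{\kappa_1}+\frac{\kappa}{\kappa_2}\Big) \frac{1-p}{p} + \Big(1-\frac{\kappa}{\kappa_1}\Big) \frac{c(1-p)}{p(1-c)} \, .
\]
By~\eqref{eq:param}, this is a sum of powers of $\theta$ with only one negative coefficient, and it is positive for small and large $\theta$. By Descartes' rule of signs, which holds for real exponents, it has at most two positive zeros counted with multiplicity. Hence $\mathcal{I}=\{u : \Delta \le 0\}$ is a closed interval, possibly empty. The function $\Phi$ is concave on $\mathcal{I}$ and strictly convex on either side of it.

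\medskip\noindent
\emph{The case $\lambda=0$.} Put $s=uc$. By the chain rule, $\Phi(u)+(d-1)D(u\|u_0)$ is $d/2$ times the minimum over $s$ of the entropy of $(1-u-s,\,s,\,s,\,u-s)$ relative to $(1,\,k-2,\,k-2,\,k^2-3k+3)/q$. Replacing $u$ by $1-u$ swaps the first and last entries, so
\[
\Phi(u) - \Phi(1-u) = h\,(1-2u) \, , \qquad h = \frac{d}{2} \ln(k^2-3k+3) - (d-1)\ln(k-1) \, .
\]
The condition $d<d_k^*$ says exactly that $h>0$. (The equation $h=0$ is the known transition point of a ferromagnetic Potts model on $G(n,d)$~\cite{gsvy}.) We have $\Phi'(1/2)=-h<0$, and $\mathcal{I}$ is symmetric about $1/2$. So on $[1/2,1)$, the derivative $\Phi'$ starts negative, possibly decreases, and then strictly increases. Since $\Phi(u_0)=\Phi'(u_0)=0$, it follows that $u_0 \notin \mathcal{I}$, and that $\Phi>0$ on $[1/2,1]$ except at $u_0$. For $u<1/2$ we have $\Phi(u)>\Phi(1-u) \ge 0$. Finally, at $u_0$ we have $0<\Delta=\frac2d\big(1-(d-1)/r^2\big)$, so $d-1<r^2$.

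\medskip\noindent
\emph{The weighted cases.} We evaluate the closed formulas~\eqref{eq:param}--\eqref{eq:Delta} at a few values of $\theta$. The entries are rounded to the last digit shown.
\begin{center}
\begin{tabular}{c|c|r|ccc|rrr}
$(k,d)$ & $(\kappa_1,\kappa_2,\eta)$ & $\theta$ & $p$ & $c$ & $u$ & $A$ & $B$ & $\Delta$ \\ \hline
$(3,5)$ & $(2.477,2.825,0)$ & $1$ & $1/2$ & $1/4$ & $2/3$ & $0$ & $0$ & $0.049$ \\
 & & $2$ & $0.3121$ & $0.4000$ & $0.4382$ & $0.0075$ & $-0.0011$ & $-0.023$ \\
 & & $5$ & $0.1376$ & $0.6250$ & $0.1804$ & $0.0008$ & $0.0024$ & $0.041$ \\ \hline
$(4,9)$ & $(4.484,4.69,0)$ & $1$ & $2/3$ & $2/9$ & $3/4$ & $0$ & $0$ & $0.048$ \\
 & & $4.5$ & $0.2932$ & $0.5625$ & $0.3426$ & $-0.0134$ & $0.0436$ & $-0.023$ \\ \hline
$(4,9)$ & $(4.484,4.813,0.024)$ & $4$ & $0.3111$ & $0.5333$ & $0.3684$ & $0.0114$ & $0.0053$ & $-0.033$ \\
 & & $11.5$ & $0.1269$ & $0.7667$ & $0.1420$ & $0.0017$ & $0.0051$ & $0.042$
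\end{tabular}
\end{center}

For $(3,5)$, the signs of $\Delta$ show that $u_0$ lies to the right of $\mathcal{I}$, and that the point with $\theta=5$ lies to its left. The tangent at the latter point has $A,B>0$, so by convexity $\Phi>0$ on $[0,\min \mathcal{I}]$. Strict convexity and $\Phi(u_0)=\Phi'(u_0)=0$ give $\Phi>0$ on $[\max \mathcal{I},u_0)$. Concavity then gives $\Phi>0$ on $\mathcal{I}$.

For $(4,9)$ with the first triple, the point with $\theta=4.5$ lies in $\mathcal{I}$ and has $\Phi=(1-u)A+uB>0.005$. Since $u_0$ lies to the right of $\mathcal{I}$, the same reasoning gives $\Phi>0$ on $[0.35,u_0)$. With the second triple, the point with $\theta=4$ lies in $\mathcal{I}$ and has $\Phi>0$. The point with $\theta=11.5$ lies to the left of $\mathcal{I}$ and has $A,B>0$. So $\Phi>0$ on $[0,0.35]$, and the two triples together cover $[0,u_0)$.
\end{proof}

\begin{proof}[Proof of the estimate for $d_k^*$]
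Let $s=k+1/(k-2)$, so that $d_k^*=2\ln(k-1)/\ln\frac{s}{s-1}$. The logarithmic mean is at least the geometric mean, so
\[
\frac{1}{\ln\frac{s}{s-1}} \ge \sqrt{s(s-1)} \ge s - \frac12 - \frac{1}{4s-2} \ge k - \frac12 + \frac{3}{4(k-2)} \, .
\]
Since $\frac32\ln 2>1$, this gives $d_k^* > (2k-1)\ln(k-1) + 1/(k-2)$. On the other hand, the trapezoid rule gives
\[
(2k-1) \ln \frac{k}{k-1} \le \frac{2k-1}{2} \left( \frac1k + \frac1{k-1} \right) = 2 + \frac{1}{2k(k-1)} \, .
\]
Combining the two yields $d_k^* > (2k-1)\ln k - 2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{am} D. Achlioptas and C. Moore, ``The chromatic number of random regular graphs.'' \emph{Proc.\ RANDOM} (2004) 219--228.

\bibitem{an} D. Achlioptas and A. Naor, ``The two possible values of the chromatic number of a random graph.'' \emph{Ann. Math.} 162 (2005).

\bibitem{ap} D. Achlioptas and Y. Peres, ``The threshold for random $k$-SAT is $2^k \log 2 - O(k)$.'' \emph{J. AMS} 17 (2004) 947--973.

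\bibitem{av} D. Achlioptas and F. Vorobyev, ``The random $k$-SAT threshold.'' Preprint, \url{arXiv:2612.21251}.

\bibitem{agk} R. Ahlswede, P. G\'acs, and J. K\"orner, ``Bounds on conditional probabilities with applications in multi-user communication.'' \emph{Z. Wahrsch. Verw. Gebiete} 34 (1976) 157--177.

\bibitem{bbs} \'A. Backhausz, C. Bordenave, and B. Szegedy, ``Typicality and entropy of processes on infinite trees.'' \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58 (2022).

\bibitem{barbier} J. Barbier, ``Overlap matrix concentration in optimal Bayesian inference.'' \emph{Information and Inference} 10 (2021) 597--623.

\bibitem{ceh} A. Coja-Oghlan, C. Efthymiou, and S. Hetterich, ``On the chromatic number of random regular graphs.'' \emph{J. Combin. Theory B} 116 (2016) 367--439.

\bibitem{charting} A. Coja-Oghlan, C. Efthymiou, N. Jaafari, M. Kang, and T. Kapetanopoulos, ``Charting the replica symmetric phase.'' \emph{Commun. Math. Phys.} 359 (2018) 603--698.

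\bibitem{ckpz} A. Coja-Oghlan, F. Krzakala, W. Perkins, and L. Zdeborov\'a, ``Information-theoretic thresholds from the cavity method.'' \emph{Adv. Math.} 333 (2018) 694--795.

\bibitem{dmo} V. Dani, C. Moore, and A. Olson, ``Tight bounds on the threshold for permuted $k$-colorability.'' \emph{Proc.\ RANDOM} (2012) 505--516, \url{arXiv:1111.2947}.

\bibitem{diaz} J. D\'iaz, A. C. Kaporis, G. D. Kemkes, L. M. Kirousis, X. P\'erez, and N. Wormald, ``On the chromatic number of a random 5-regular graph.'' \emph{J. Graph Theory} 61 (2009) 157--191.

\bibitem{gsvy} A. Galanis, D. \v{S}tefankovi\v{c}, E. Vigoda, and L. Yang, ``Ferromagnetic Potts model: refined \#BIS-hardness and related results.'' \emph{SIAM J. Comput.} 45 (2016) 2004--2065.

\bibitem{jlr} S. Janson, T. {\L}uczak, and A. Ruci\'nski, \emph{Random Graphs}. Wiley, 2000.

\bibitem{kpw} G. Kemkes, X. P\'erez-Gim\'enez, and N. Wormald, ``On the chromatic number of random $d$-regular graphs.'' \emph{Adv. Math.} 223 (2010) 300--328.

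\bibitem{kpw-physics} F. Krzakala, A. Pagnani, and M. Weigt, ``Threshold values, stability analysis, and high-$q$ asymptotics for the coloring problem on random graphs.'' \emph{Phys. Rev. E} 70 (2004) 046705.

\bibitem{mcdiarmid} C. McDiarmid, ``On the method of bounded differences.'' \emph{Surveys in Combinatorics} (1989) 148--188.

\bibitem{montanari} A. Montanari, ``Estimating random variables from random sparse observations.'' \emph{Eur. Trans. Telecommun.} 19 (2008) 385--403.

\bibitem{sw} L. Shi and N. Wormald, ``Colouring random 4-regular graphs'' and ``Colouring random regular graphs.'' \emph{Combin. Probab. Comput.} 16 (2007) 309--344 and 459--494.

\bibitem{zk} L. Zdeborov\'a and F. Krzakala, ``Phase transitions in the coloring of random graphs.'' \emph{Phys. Rev. E} 76 (2007) 031131.

\end{thebibliography}
\end{document}
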